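\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\mD}{\mathcal{D}}
\newcommand{\mT}{\mathcal{T}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Cc}{C_c^\infty}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\sgn}{sgn}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\allowdisplaybreaks

\begin{document}

\title[No selection principle for dissipative solutions]{No selection principle for dissipative solutions of the variational wave equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Dissipative solutions of the Hunter--Saxton equation form a Lipschitz continuous flow. We show that this has no counterpart for the variational wave equation, from which that model is derived. Even for smooth, compactly supported data, no choice of dissipative solutions depends continuously on the data, and no Borel measurable choice is local in space and time. For a dense set of finite energy data, the viscous approximations do not converge to a dissipative solution.
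\end{abstract}

\maketitle

\section{Introduction}

In this paper, we ask whether dissipative solutions of the nonlinear variational wave equation
\begin{equation}\label{VW}\tag{VW}
u_{tt}-c(u)\big(c(u)u_x\big)_x=0,
\end{equation}
with initial data $(u,u_t)|_{t=0}=(u_0,u_1)$, can be organized into a well-behaved flow. The wave speed $c$ is smooth and positive, $c'>0$, and $c$, $1/c$, $c'$, $c''$ are bounded.

The equation describes orientation waves in a nematic liquid crystal. Its weakly nonlinear, unidirectional waves obey the Hunter--Saxton equation \cite{HS}. Smooth solutions may break in finite time \cite{GHZ}. The function $u$ then stays continuous, while one of the Riemann invariants
\[
R=u_t+c(u)u_x,\qquad S=u_t-c(u)u_x
\]
tends to $+\infty$ and energy concentrates. Keeping this energy gives conservative solutions. Discarding it gives dissipative solutions, which are recognized by a lower bound on $R$ and $S$, see \cite{BHY}.

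For the Hunter--Saxton equation both choices, and those in between, lead to a good theory. Dissipative solutions form a Lipschitz semigroup \cite{BCo} and are unique \cite{Daf}. The $\alpha$-dissipative solutions, which lose a fraction $\alpha$ of the concentrated energy, were constructed in \cite{GN}. Grunert and Tandy \cite{GT,GT2} found metrics in which their flow is Lipschitz continuous, and Gao and Liu \cite{GL} recently proved uniqueness under an explicit dissipation rule. Dissipative solutions of the Camassa--Holm equation are unique as well \cite{Jam,Gru}.

For \eqref{VW}, the conservative theory comprises existence \cite{BZ,HR}, uniqueness \cite{BCZ}, and a Lipschitz metric \cite{BCh}. Dissipative solutions were constructed by Zhang and Zheng \cite{ZZ1,ZZ2}. Bressan and Huang \cite{BH} asked whether characteristic coordinates generate a semigroup of such solutions. They obtained existence by compactness and left uniqueness open, see also \cite{GV}.

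A failure of uniqueness would not settle the matter, since a further admissibility condition or a vanishing viscosity limit might still pick out the right solution. Our concern is whether any such choice is possible. Call a rule that assigns one dissipative solution to each initial datum a \emph{selection}. Call it \emph{local} if two selected solutions that agree just before a point of space-time also agree just after it. Every semigroup with a finite speed of propagation is local. We prove the following, for every wave speed as above.
\begin{itemize}
\item No selection is both Borel measurable and local, even if only smooth, compactly supported data are considered (Theorem~\ref{thm:main}).
\item No selection is continuous from $\Cc$ to the space of distributions (Theorem~\ref{thm:cont}). Hence the metrics of \cite{GT,BCh} have no analogue for dissipative solutions of \eqref{VW} (Corollary~\ref{cor:metric}).
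\item Given any sequence of viscosities tending to zero, the viscous solutions fail to converge to a dissipative solution for a dense set of data in $H^1\times L^2$ (Theorem~\ref{thm:visc}).
\end{itemize}
In particular, a measurable semiflow obtained by an abstract selection procedure, as in \cite{BFH} for the Euler equations, cannot have a finite speed of propagation here.

The cause is an interaction between the two families of waves, which is absent from the Hunter--Saxton equation. Let a packet of forward waves break inside a thin packet of backward waves. The place where it breaks decides how much of the thin packet crosses its energy, and so changes the energy of the thin packet. This in turn moves the breaking points of the forward packets that the thin one meets later. We arrange infinitely many such events, accumulating backward in time at one point. If $s_n\in[-1,1]$ records the place of the $n$th event, then \emph{every} dissipative solution satisfies
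\[
s_n=\cl(\theta_n-ps_{n+1}-qs_{n+2})+O(1/n),\qquad \cl(s)=\max\{-1,\min\{s,1\}\}.
\]
Here $0<p<1<q$, and the numbers $\theta_n$ can be prescribed through the initial data. Such a recursion can transmit a sign and reverse it at will. A local selection would therefore evaluate a product of infinitely many independent signs, which no measurable function can do.

This last step is the classical argument behind Tsirelson's example of a stochastic equation without strong solutions \cite{Ts}. Discrete models in which information arrives from infinitely small scales are studied in \cite{MR}. Lack of selection by viscosity is known for transport by a given rough vector field \cite{CCS}. Discontinuous dependence was found in \cite{BZZ} for unidirectional models with a non-convex flux, whereas $c'>0$ corresponds to the convex case, which is well posed there.

Section~2 shows that every dissipative solution solves the characteristic system of \cite{BH}. For this we adapt an argument of Dafermos \cite{Daf}. Section~3 constructs the data in Lagrangian coordinates and derives the recursion, with one technical estimate postponed to the appendix. The main results are stated and proved in Section~4.

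\section{From Eulerian to Lagrangian variables}

Rescaling $x$ and $u$, we may assume that $c(0)=1$ and $c'(0)=4$. Set
\[
\gamma=\frac{c'}{4c},\qquad \kappa=\frac{\gamma}{\sqrt c},\qquad \Lambda(u)=\int_0^u\sqrt{c(s)}\,ds,\qquad \mD=H^1(\R)\times L^2(\R).
\]

\begin{defn}[Dissipative solution]\label{def:diss}
A continuous function $u$ on $\R\times[0,T]$ is a dissipative solution with data $d\in\mD$ if
\begin{itemize}
\item $R$ and $S$ are weakly continuous in $t$ with values in $L^2(\R)$, and $(u,u_t)|_{t=0}=d$,
\item $u_{tt}-(c^2u_x)_x+cc'u_x^2=0$ in the sense of distributions,
\item $\int(R^2+S^2)\,dx$ never exceeds its initial value,
\item $R$ and $S$ are bounded from below on $\R\times[t_0,T]$ for every $t_0>0$.
\end{itemize}
\end{defn}

The existence theorems quoted above are not used in our proofs. Solutions with bounded data in $\mD$ are uniformly bounded and H\"older continuous. For them, convergence in distributions is the same as locally uniform convergence, and we use this topology.

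\begin{defn}[Selection]\label{def:sel}
A selection on a subset of $\mD$ assigns to each $d$ in that set a dissipative solution $u_d$ on $\R\times[0,T]$ with data $d$. It is
\begin{itemize}
\item Borel, if $d\mapsto u_d$ is Borel measurable,
\item local, if two selected solutions that agree for $t<t_*$ near a point $(x_*,t_*)$ with $0<t_*<T$ agree in a neighbourhood of this point,
\item initially local, if $u_d=u_{d'}$ near $(x_*,0)$ whenever $d=d'$ near $x_*$.
\end{itemize}
\end{defn}

Backward and forward characteristics are solutions of $y_t=-c(u)$ and $z_t=c(u)$. We label them by $X$ and $Y$, and along them we introduce
\begin{equation}\label{vars}
a=\Big(\frac{y_X}{2\sqrt c}\Big)^{1/2},\quad b=Ra,\qquad A=\Big(\frac{-z_Y}{2\sqrt c}\Big)^{1/2},\quad B=SA,\qquad v=\Lambda(u).
\end{equation}
A backward wave breaks when $a$ reaches zero, and a forward wave when $A$ does. Let $H$ be the indicator function of $(0,\infty)$, and regard $\kappa$ as a function of $v$, so that $\kappa(0)=1$. The Lagrangian system for $Z=(a,b,A,B,v)$ is
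\begin{equation}\label{L}
\begin{aligned}
a_Y&=-\kappa\, bA_+^2, &\qquad b_Y&=-\kappa\, a_+B^2H(A), &\qquad v_Y&=A_+B,\\
A_X&=-\kappa\, Ba_+^2, & B_X&=-\kappa\, A_+b^2H(a).
\end{aligned}
\end{equation}
Its solutions are bounded measurable functions that satisfy the equations in integrated form on almost every vertical or horizontal line. After breaking, $a$ or $A$ continues to negative values, which do not affect the other family. Before breaking, \eqref{L} is the system of \cite{BH}, whose unknowns are $2\arctan(b/a)$, $2\sqrt c\,(a^2+b^2)$, and their forward analogues. Since $(A_+B)_X=(a_+b)_Y$, the relation $v_X=a_+b$ holds whenever the data satisfy it.

\begin{lem}\label{lem:rep}
Let $u$ be a dissipative solution with $R,S\geq-M$ on $\R\times[t_0,T]$, where $t_0\geq0$. From each point of the line $t=t_0$ issues exactly one characteristic of each family. Choose labels such that $y(\cdot,t_0)$ and $z(\cdot,t_0)$ are Lipschitz, $y_X>0>z_Y$ a.e.\ at $t=t_0$, and the quantities \eqref{vars} are bounded there. Let $t(X,Y)$ be the time at which the two characteristics meet.

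Then \eqref{L} has a solution on the domain of $t(X,Y)$ such that
\begin{equation}\label{tXY}
\sqrt{c(u)}\,t_X=a_+^2,\qquad \sqrt{c(u)}\,t_Y=A_+^2.
\end{equation}
Moreover, $(a,b,v)$ is given by \eqref{vars} from $t=t_0$ until $a$ vanishes, and $(A,B)$ until $A$ vanishes.
\end{lem}

\begin{proof}
The equation can be written as $R_t-(cR)_x=-\gamma(R-S)^2$. As $u$ is bounded and locally in $H^1$, the product rule gives $f_t-(cf)_x=g$ for the three pairs
\[
(f,g)=\Big(\frac1{\sqrt c},-2\kappa R\Big),\quad \Big(\frac R{\sqrt c},-\kappa(R^2+S^2)\Big),\quad \Big(\frac{\Lambda}{\sqrt c},S-2\kappa R\Lambda\Big).
\]
Let $y_1\leq y_2$ be backward characteristics, which exist by Peano's theorem. Test with the function that equals $1$ between them and falls linearly to $0$ in two layers of width $h$. In a layer, $|c(u)-c(u(y_i))|\leq C\sqrt h\,\|u_x\|_{L^2(\mathrm{layer})}$. The layers therefore contribute at most $C\int\|u_x\|_{L^2(\mathrm{layer})}\|f\|_{L^2(\mathrm{layer})}\,dt$ to the flux, and this tends to zero with $h$. Thus
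\begin{equation}\label{balance}
\frac{d}{dt}\int_{y_1}^{y_2}f\,dx=\int_{y_1}^{y_2}g\,dx.
\end{equation}
For the first pair $g\leq CMf$. By Gr\"onwall's inequality, characteristics are unique forward in time, and $y(X,t)$ is nondecreasing and Lipschitz in $X$.

Put $P=y_X/(2\sqrt c)$ and substitute $x=y(X,t)$ in \eqref{balance}. For almost every $X$, the functions $P$, $RP$, and $\Lambda P$ have representatives that are absolutely continuous in $t$, with
\[
P_t=-2\gamma RP,\qquad (RP)_t=-\gamma(R^2+S^2)P,\qquad (\Lambda P)_t=\Lambda P_t+\sqrt c\,SP.
\]
Since $P_t\leq CMP$, the function $P$ stays zero once it vanishes. Until then
\begin{equation}\label{ode}
a_t=-\gamma b,\qquad b_t=-\gamma S^2a,\qquad v_t=\sqrt c\,S.
\end{equation}
Here $b$ is nonincreasing and $b\geq-Ma$. So $b$ is bounded and has a nonnegative limit at the breaking time. The forward family is treated in the same way.

At every Lebesgue point of $X\mapsto P(X,\cdot)\in C([t_0,T])$, the derivative $y_X=2\sqrt c\,P$ exists for all $t$. The function $t(X,Y)$ is Lipschitz, and differentiating $y(X,t)=z(Y,t)$ gives $2c\,t_X=y_X$ and $2c\,t_Y=-z_Y$ a.e. Now substitute $t=t(X,Y)$ in \eqref{ode}. We may replace $S$ by $B/A$ where $aA>0$, because for fixed $Y$ the preimage of a null set of times meets $\{t_X>0\}$ in a null set. This gives \eqref{L} up to breaking. Afterwards we use \eqref{L} to define the variables, first $v$ and then $a$ and $A$. As $b$ and $B$ are then constant and nonnegative, $a$ and $A$ remain nonpositive, and \eqref{tXY} follows.
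\end{proof}

The next lemma allows us to take $t_0=0$.

\begin{lem}\label{lem:lower}
If $R$ and $S$ are bounded from below at $t=0$, then they are bounded from below on $\R\times[0,T]$.
\end{lem}

\begin{proof}
By weak continuity and the energy inequality, $R(t_0)\to R(0)$ in $L^2$ as $t_0\to0$. Apply Lemma~\ref{lem:rep} from $t_0>0$, with labels for which $a^2+b^2=A^2+B^2=1$ initially. Until $a$ vanishes, \eqref{ode} gives $(\sqrt c\,b^2)_Y=2\gamma H(A)(ABb^2-abB^2)$. Together with the symmetric formula, this yields
\[
\big(\sqrt c\,b^2H(a)\big)_Y+\big(\sqrt c\,B^2H(A)\big)_X\leq0.
\]
Integrating over the past of a point, we find $\int S^2dt=\int c^{-1/2}B^2H(A)\,dY\leq C$ along almost every unbroken backward characteristic, with $C$ independent of $t_0$. By \eqref{ode}, $a^2+b^2\leq C$ there. Since $(b/a)_t\geq-\gamma S^2$, the value of $R$ drops by at most a constant $C_1$.

Let $R(0)\geq-M$. Unbroken characteristics cover almost every point. Hence the set where $t>t_0$ and $R<-M-1-C_1$ has measure at most
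\[
C\int_{\{R(t_0)<-M-1\}}\big(1+R(t_0)^2\big)\,dx\leq C\|R(t_0)-R(0)\|_2^2.
\]
Let $t_0\to0$, and argue likewise for $S$.
\end{proof}

\section{A cascade of wave breaking in Lagrangian coordinates}

We now study \eqref{L} for $X,Y\geq0$ with the data
\begin{equation}\label{data}
(a,b,v)(X,0)=\Big(a_0(X),\,1,\,\int_0^Xa_0\Big),\qquad (A,B)(0,Y)=(A_0(Y),1),
\end{equation}
where $a_0$ and $A_0$ are small. In this regime $a$ and $A$ are roughly the times left until breaking. Fix $\lambda=1.01$, and let $\eps_n=\lambda^{-n}$ and $\eps_\infty=0$. Constants, including those in $O(\cdot)$ and $\asymp$, do not depend on $n$, on the solution, or on a large integer $n_0$, which is chosen last.

We begin with the $Y$-axis. Place intervals $J_n$ and $K_n$, of lengths $n^{-2}$ and $n^{-3}$, side by side in the order $\dots,J_{n+1},K_{n+1},J_n,K_n,\dots$, accumulating at $0$. Let $Y_n$ be the midpoint of $K_n$. Set $\bar A=\eps_n$ on $J_n$. On $K_n$ let $\bar A$ rise from $\eps_n$ to $\eps_{n-1}$ as a rescaled copy of one smooth monotone step, which is constant on the outer quarters and has risen halfway at the midpoint. Define
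\[
\tau_j(Y)=\int_0^Y(\bar A-\eps_j)_+^2\,dY'.
\]
For $n<j\leq\infty$ we have
\begin{equation}\label{tau}
\tau_j(Y_n)\asymp n^{-2}\eps_n^2,\qquad \tau_j'\asymp\eps_n^2\ \text{ on }[Y_{n+1},Y_n].
\end{equation}
For large $j$, let $k(j)$ be the largest $k$ with $\tau_\infty(Y_k)\geq j\sqrt{\eps_j}$. Then $k(j)/j\to1/4$, and
\[
h_j:=\tau_\infty(Y_{k(j)})\asymp j\sqrt{\eps_j}.
\]

On the $X$-axis, place intervals $\dots,V_{j+1},D_{j+1},V_j,D_j,\dots$ in the same way, for $j\geq n_0-1$. Each $V_j$ consists of an interval $I_j$ of length $j^{-2}$, with midpoint $\xi_j$, and two adjacent \emph{flanks} of length $j^{-10}$. Set
\[
a_0=h_j\ \text{ on }D_j,\qquad a_0=\tau_j\circ\Gamma\ \text{ on }V_j.
\]
The function $\Gamma$ predicts the height at which a backward wave breaks. It equals $Y_{j-2}$ on $I_j$, and $\tau_j^{-1}(h_{j+1})$ and $\tau_j^{-1}(h_j)$ at the left and right ends of $V_j$. By \eqref{tau}, these two values differ from $Y_{k(j+1)}$ and $Y_{k(j)}$ by $O(\eps_j/\eps_{k(j)})$, which is exponentially small. On each flank we take $\Gamma$ smooth, monotone, constant near the ends, and affine where its values are at least $j^{-4}$ away from both end values, with $|\Gamma^{(m)}|\leq C_mj^{14m}$.

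Since $\int_{V_j}a_0^2=O(j^{-8}\eps_j)$, we can choose the lengths $|D_j|\asymp j^{-2}$ so that
\[
\Theta(X):=\int_0^Xa_0^2\,dX'\quad\text{satisfies}\quad\Theta(\xi_j)=\eps_j.
\]
Thus the forward packet $J_n$ is aimed at the thin backward packet $I_n$, which then crosses $J_{n-1}$ and $J_{n-2}$ and breaks in $K_{n-2}$. On $I_n$ the function $a_0$ has the constant value
\begin{equation}\label{en}
e_n=\tau_n(Y_{n-2})=\big[(\lambda-1)^2+(\lambda^2-1)^2+O(1/n)\big]\,n^{-2}\eps_n^2.
\end{equation}
A forward wave in $J_n$ needs about the time
\[
w_n:=\tfrac12n^{-2}e_n^2\asymp n^{-6}\eps_n^4
\]
to cross half of $I_n$. Finally, define $X_n\in D_n$ by $\Theta(X_n)=\eps_n+\frac14(\eps_{n-1}-\eps_n)$, and let $Q_n=[0,X_n]\times[0,Y_n]$ for $n\geq n_0$. Both sides of $Q_n$ are shorter than $1$.

Let $J_n^+$ be the closed $n^{-4}$-neighbourhood of $J_n$. The components of $\Gamma^{-1}(J_n^+)$ are called the \emph{ramps} of level $n$. They are finite in number and lie in flanks with $j\geq n+3$, so their total length is at most $n^{-9}$. Each ramp $\mT$ is mapped affinely onto $J_n^+$, where $\bar A$ is constant. Hence
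\begin{equation}\label{ramp}
a_0\text{ is affine on }\mT,\qquad a_0\leq C\eps_n^2,\qquad |a_0'|\asymp n^{-2}\eps_n^2/|\mT|.
\end{equation}

\begin{defn}[Admissible data]
Let $m_*$ be the absolute constant from Lemma~\ref{lem:focus}. Let $\chi_n$ be a standard cutoff function that equals $1$ on $J_n$ and is supported within distance $n^{-3}/8$ of $J_n$. The data \eqref{data} are admissible if $a_0$ is as above and
\[
A_0=\bar A+\sum_{n\geq n_0}\chi_n\psi_n,
\]
where $\psi_n$ is a polynomial of degree at most $m_*$ with $|\psi_n|\leq\eps_n^{4/3}$ on $J_n$.
\end{defn}

The heights in these profiles decay exponentially, while all lengths are powers of the index. Therefore $a_0$ and $A_0$, extended by zero to negative arguments, are $C^\infty$. They are positive for positive arguments, and $A_0$ depends continuously in $C^\infty$ on $\psi=(\psi_n)$ in the product topology.

\begin{lem}\label{lem:apriori}
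Let $Z$ be a solution on $Q_n$ with admissible data, and write $\eps=\eps_n$.
\begin{enumerate}[\upshape(i)]
\item We have $a\leq a_0$, $A\leq A_0$, $b=1+O(a_0)$, $B=1+O(\eps)$, $v=O(n\sqrt\eps)$, and
\[
A=A_0-\Theta+O(n\eps^{3/2})=\bar A-\Theta+O(\eps^{4/3}).
\]
\item On $[0,X_{n+1}]\times[Y_{n+1},Y_n]$ we have $A\asymp\eps$. On $[X_{n+1},X_n]\times[0,Y_n]$ we have $a=a_0(1+O(1/n))$.
\item If $X$ is not in a ramp of level $n$, then $a(X,\cdot)$ has a constant, nonzero sign on $J_n$, which is the same for all solutions. On $I_j$ this sign is positive for $n\leq j\leq n+2$ and negative for $j\geq n+3$.
\end{enumerate}
\end{lem}

\begin{proof}
As long as $b,B\geq0$, each of $a$, $b$, $A$, $B$ is nonincreasing along its characteristic. Since $a_0\leq Cn\sqrt\eps$ and $A_0\leq C\eps$, integration of \eqref{L} gives the first five bounds. They keep $b,B\geq\frac12$, so by continuity in $X+Y$ they hold on all of $Q_n$. Now $a=a_0+O(\eps^2)$, and the equation for $A$ completes (i). The first half of (ii) follows from the definitions of $X_{n+1}$ and $Y_{n+1}$.

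Inserting (i) into the equation for $a$, we obtain for $j\geq n$
\[
a(X,Y)=\begin{cases}
\tau_j(\Gamma(X))-\tau_j(Y)+O(n^{-8}\eps^2),&X\in V_j,\\
h_j-\tau_\infty(Y)+O(\eps\eps_j+\eps^{7/3}),&X\in D_j.
\end{cases}
\]
This gives the second half of (ii), since $\tau_n(Y_n)=O(n^{-3}\eps^2)$, $a_0\geq e_n$ on $V_n$, and $h_n,h_{n+1}\geq\sqrt\eps$. For $X\in V_j$ with $j>n$, (iii) follows from \eqref{tau}, because $|\Gamma(X)-Y|\geq n^{-4}$. For $X\in D_j$ with $j\leq2n$ we have $h_j\geq\eps$, so $a>0$. For $j>2n$ the error is $O(\eps^{7/3})$, and we use \eqref{tau} and $Y_{k(j)}\notin J_n^+$.
\end{proof}

The rectangles in (ii), taken for all levels from $n$ on, tile $Q_n$. Backward waves break only in those of the first kind, and forward waves only in those of the second kind.

\begin{lem}\label{lem:comp}
Let $Z^k$ be solutions on $Q_n$ with admissible data, either of \eqref{L} or of \eqref{L} with $H$ replaced by $H_k(s)=\min\{1,ks_+\}$. Suppose that $A_0^k\to A_0$ uniformly. Then a subsequence converges to a solution of \eqref{L}. The convergence is uniform for $v$, uniform on almost every vertical line for $(a,b)$, and uniform on almost every horizontal line for $(A,B)$.
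\end{lem}

\begin{proof}
The proof of Lemma~\ref{lem:apriori}(i) also applies with $H_k$. So the $v^k$ are uniformly Lipschitz, and we may assume that they converge. As $A^k$ is monotone in $X$, the coefficients $\kappa A_+^2$ and $\kappa B^2H(A)$, or $\kappa B^2H_k(A)$, have uniformly bounded variation in $X$. By Helly's theorem, along a subsequence their integrals over $[0,Y]$ converge for every $X$ and every rational $Y$. Thus they converge weakly-$*$ on every vertical line. There $(a^k,b^k)$ is uniformly Lipschitz, and each of its limit points solves the same Lipschitz ODE. Hence it converges uniformly. The same argument applies to $(A^k,B^k)$.

It remains to pass to the limit in $A_+H(a)$ and $a_+H(A)$. For the first product this is clear where $a\neq0$. On $\{a=0\}$ we have $a_Y=0$ a.e., so $A_+=0$ a.e., and the product converges there too. The second is symmetric.
\end{proof}

We can now find smooth data for which each $J_n$ breaks close to the centre of $I_n$.

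\begin{prop}\label{prop:ref}
There are admissible data $A_0^*$, with $|\psi_n^*|\leq Cn\eps_n^{3/2}$ on $J_n$, and a solution $Z^*$ on $Q_{n_0}$ such that for all $n\geq n_0$
\begin{equation}\label{tuned}
A^*(X,Y)=e_n^2(\xi_n-X)+O(w_n/n)\quad\text{on }I_n\times J_n.
\end{equation}
\end{prop}

\begin{proof}
Replace $H$ by $H_k$. The system is then locally Lipschitz and has a priori bounds. Hence it has a unique solution on $Q_{n_0}$, which depends continuously on $\psi$. Let $\Pi_n$ be the orthogonal projection of $L^2(J_n)$ onto the polynomials of degree at most $m_*$. It is bounded in the supremum norm, uniformly in $n$. By Lemma~\ref{lem:apriori}(i), $A(\xi_n,\cdot)=\psi_n+O(n\eps_n^{3/2})$ on $J_n$. So
\[
\psi\mapsto\big(\psi_n-\Pi_nA(\xi_n,\cdot)\big)_{n\geq n_0}
\]
maps the compact convex set of admissible $\psi$ continuously into itself. By the Schauder--Tychonoff theorem it has a fixed point, for which $|\psi_n|\leq Cn\eps_n^{3/2}$ and $\Pi_nA(\xi_n,\cdot)=0$. By Lemma~\ref{lem:comp}, these properties survive as $k\to\infty$. Lemma~\ref{lem:focus} now gives \eqref{tuned} at $X=\xi_n$. The equation for $A$ and Lemma~\ref{lem:apriori}(ii) extend it to $I_n$.
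\end{proof}

\begin{defn}[Controls and signals]
A control is a sequence $\theta=(\theta_n)_{n\geq n_0}$ in $[-4,4]$, and the set of controls carries the product topology. A $\theta$-solution is any solution of \eqref{L} with the admissible data
\[
A_0^\theta=A_0^*+\sum_{n\geq n_0}\theta_nw_n\chi_n.
\]
Its signal $s_n$ is the mean value of $\sgn A$ over $I_n\times J_n$.
\end{defn}

Next we compare two solutions, writing $\Delta$ for their difference. On a horizontal segment, the set where $\Delta H(A)\neq0$ is an interval. On it $|A|\leq|\Delta A|$, and $-A_X\asymp a_+^2$. This and the symmetric argument give
\begin{equation}\label{shift}
\int a_+^2|\Delta H(A)|\,dX\leq C\sup_X|\Delta A|,\qquad \int A_+^2|\Delta H(a)|\,dY\leq C\sup_Y|\Delta a|.
\end{equation}
On a rectangle we put $\|f\|=\int\sup_Y|f|\,dX$ for $f=\Delta a,\Delta b$, and $\|f\|=\int\sup_X|f|\,dY$ for $f=\Delta A,\Delta B$, while $\|\Delta v\|=\sup|\Delta v|$. The subscript in $\|\cdot\|_n$ refers to the rectangle $Q_n$.

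A solution is determined by its data and its behaviour near the origin.

\begin{lem}\label{lem:causal}
Let $Z$ be a $\theta$-solution and $Z'$ a $\theta'$-solution on $Q_n$. If $\theta_j=\theta_j'$ for $j\geq n$ and $Z=Z'$ near the origin, then $Z=Z'$ on $Q_n$.
\end{lem}

\begin{proof}
By induction we may assume that $Z=Z'$ on $Q_{n+1}$. Consider a vertical strip of width $h$ in the first rectangle of Lemma~\ref{lem:apriori}(ii), and suppose that the solutions agree to the left of it. There $H(A)=1$. With $N=\|\Delta A\|+\|\Delta B\|$, Gr\"onwall's inequality in $Y$ gives $|\Delta a|+|\Delta b|+|\Delta v|\leq CN$. Gr\"onwall's inequality in $X$, together with \eqref{shift} and $A\asymp\eps_n$, then gives $N\leq ChN/\eps_n$. So $N=0$ for small $h$, and finitely many strips cover the rectangle. The second rectangle is treated symmetrically, using $v_X=a_+b$.
\end{proof}

From now on $\Delta Z=Z-Z^*$, where $Z$ is a $\theta$-solution on $Q_n$. Set
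\begin{gather*}
N_n=\|\Delta a\|_n+\eps_n^2\|\Delta b\|_n+\|\Delta A\|_n+\eps_n\|\Delta B\|_n+\|\Delta v\|_n,\\
W_n=\iint_{Q_n}a_0(X)\,|\Delta H(A)|\,dX\,dY,
\end{gather*}
and let $W_n'$ be the part of $W_n$ that comes from $X\notin\bigcup_jI_j$.

\begin{lem}\label{lem:diff}
Every $\theta$-solution on $Q_n$ satisfies
\[
N_n+\eps_n^2W_n\leq Cw_n,\qquad \eps_n^2W_n'\leq Cw_n/n.
\]
\end{lem}

\begin{proof}
Write $\eps=\eps_n$. Subtracting the equations for $b$ and $a$, and using Lemma~\ref{lem:apriori}(i), we get
\begin{gather}
\Delta b=-\int_0^Y\kappa a_+B^2\,\Delta H(A)\,dY'+\tilde b,\qquad \int\sup_Y|\tilde b|\,dX\leq CN_n/\eps,\label{db}\\
\sup_Y|\Delta a|\leq C\eps^2\sup_Y|\Delta b|+C\eps N_n.\label{da}
\end{gather}
Hence $\|\Delta a\|_n+\eps^2\|\Delta b\|_n\leq C(\eps^2W_n+\eps N_n)$. By Lemma~\ref{lem:apriori}(ii) and \eqref{shift}, the integral of $A_+|\Delta H(a)|$ over $Q_n$ is at most $C\sum_{k\geq n}\eps_k^{-1}\|\Delta a\|_k$. The remaining equations therefore give
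\begin{align*}
\eps\|\Delta B\|_n&\leq C\Big(\eps\sum_{k\geq n}\eps_k^{-1}\|\Delta a\|_k+\eps^2\|\Delta b\|_n+\eps N_n\Big),\\
\|\Delta A\|_n&\leq C\big(w_n+\eps\|\Delta B\|_n+\|\Delta a\|_n+\eps N_n\big),\\
\|\Delta v\|_n&\leq C\big(\|\Delta A\|_n+\eps\|\Delta B\|_n\big).
\end{align*}
Put $U_n=w_n+\eps_n^2W_n$. Since $W_k\leq W_n$, we have $U_k\leq C(\eps_k/\eps)^2U_n$ for $k\geq n$. Combining the estimates in the order listed,
\[
N_n\leq CU_n+C\eps\sum_{k\geq n}N_k.
\]
The series converges, as $N_k\leq C\eps_k$ by Lemma~\ref{lem:apriori}(i). Summing over all levels from $n$ on and absorbing the series, we find $N_n\leq CU_n$.

To bound $W_n$ we split it into three parts. For $X\in I_j$, Lemma~\ref{lem:apriori}(i) shows that $\Delta H(A)$ vanishes unless $Y\in[Y_{j+1},Y_j]$. So the intervals $I_j$ contribute at most $C\sum_{j\geq n}j^{-4}e_j\leq Cw_n/\eps^2$. By Lemma~\ref{lem:apriori}(ii) and \eqref{shift},
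\[
\iint_{Q_j}a_0^2\,|\Delta H(A)|\,dX\,dY\leq CN_j.
\]
The flanks have total length $O(n^{-9})$, so by the Cauchy--Schwarz inequality they contribute at most $Cn^{-9/2}U_n^{1/2}$. The intervals $D_j$ contribute at most $C\sum_{j\geq n}\eps_j^{-1/2}N_j\leq C\eps^{-1/2}U_n$. Thus
\[
U_n\leq Cw_n+\eps^2W_n',\qquad \eps^2W_n'\leq Cn^{-3/2}(w_nU_n)^{1/2}+C\eps^{3/2}U_n,
\]
and both claims follow.
\end{proof}

We are ready to derive the recursion. Its coefficients are
\[
p=\frac{2\lambda^{-4}}{1+(1+\lambda)^2}\approx0.38,\qquad q=\frac{2(1+\lambda)^2\lambda^{-8}}{1+(1+\lambda)^2}\approx1.48.
\]

\begin{thm}\label{thm:rec}
Every $\theta$-solution on $Q_n$ satisfies
\begin{equation}\label{rec}
s_n=\cl(\theta_n-ps_{n+1}-qs_{n+2})+O(1/n).
\end{equation}
\end{thm}

\begin{proof}
Write $\eps=\eps_n$. The quotient $\sigma=A/B$ solves $\sigma_X=-\kappa a_+^2+\kappa\sigma_+^2b^2H(a)$. Hence, on $I_n\times J_n$,
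\begin{align*}
\Delta\sigma=\theta_nw_n&+\int_0^X\Big[-\Delta(\kappa a_+^2)+\Delta(\kappa\sigma_+^2)\,(b^*)^2H(a^*)\Big]dX'\\
&+\int_0^X\kappa\sigma_+^2(b^*)^2\Delta H(a)\,dX'+\int_0^X\kappa\sigma_+^2H(a)\,\Delta(b^2)\,dX'.
\end{align*}
Call a term $f$ negligible if $\int_{J_n}\sup_X|f|\,dY\leq Cn^{-3}w_n$. For the first integral this quantity is $O(n\sqrt\eps\,N_n)$, so it is negligible.

The second integrand vanishes outside the ramps, by Lemma~\ref{lem:apriori}(iii). On the ramps $|\Delta b|\leq Ca_0\leq C\eps^2$, and hence $|\Delta a|\leq C\eps^4$ by \eqref{da}. By \eqref{shift}, the second integral contributes $O(n^{-9}\eps^4)$ and is negligible.

In the third integral we insert \eqref{db} and use $\sigma_+\leq C\eps$. By Lemma~\ref{lem:diff}, the contributions of $\tilde b$ and of $X'\notin\bigcup_jI_j$ are negligible. So is that of $I_n$, where $\sigma_+=O(\eps^{4/3})$. On $I_j$ with $j\geq n+3$ we have $H(a)=0$. There remain $j=n+1$ and $j=n+2$, for which
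\[
H(a)=1,\qquad \kappa\sigma_+^2(b+b^*)=2(\eps_n-\eps_j)^2(1+O(1/n)).
\]
For $X'\in I_j$, the integrand in \eqref{db} is supported in $[Y_{j+1},Y_j]$, where $\kappa a_+B^2=e_j(1+O(1/n))$. This interval lies below $J_n$ and exceeds $J_j$ by a length $O(n^{-3})$. Moreover,
\[
\iint_{I_j\times J_j}\Delta H(A)\,dX\,dY=\tfrac12j^{-4}(s_j-s_j^*),
\]
and $s_j^*=O(1/n)$ by \eqref{tuned}. So $I_j$ contributes $-(\eps_n-\eps_j)^2e_jj^{-4}(s_j+O(1/n))$. By \eqref{en}, this equals $-pw_ns_{n+1}+O(w_n/n)$ for $j=n+1$, and $-qw_ns_{n+2}+O(w_n/n)$ for $j=n+2$.

Adding $\sigma^*$, which is given by \eqref{tuned}, we arrive at
\[
\sigma/w_n=2n^2(\xi_n-X)+\theta_n-ps_{n+1}-qs_{n+2}+f(X,Y),
\]
where the mean of $\sup_X|f|$ over $J_n$ is $O(1/n)$. The first term on the right is uniformly distributed in $[-1,1]$ as $X$ runs through $I_n$. Averaging $\sgn\sigma=\sgn A$, first in $X$ and then in $Y$, gives \eqref{rec}.
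\end{proof}

\section{Selections in Eulerian variables and the loss of stability}

We first turn the controls into Cauchy data. Two families are needed: a smooth one, and one that is already singular at the initial time.

\begin{lem}\label{lem:data}
Let $T>0$, and let $\mathcal U$ be either
\begin{enumerate}[\upshape(a)]
\item the space $\Cc(\R)\times\Cc(\R)$, or
\item a nonempty open subset of $\mD$.
\end{enumerate}
There are a continuous map $\theta\mapsto d_\theta\in\mathcal U$, an integer $n_1$, and a point $(x_*,t_*)$ with the properties below. Here $0<t_*<T$ in case {\upshape(a)}. In case {\upshape(b)}, $t_*=0$ and $d_\theta$ does not depend on $T$. Let $u$ and $u'$ denote dissipative solutions on $\R\times[0,T]$ with data $d_\theta$ and $d_{\theta'}$, and let $n\geq n_1$.
\begin{enumerate}[\upshape(i)]
\item Each $u$ determines a $\theta$-solution on $Q_{n_1}$, whose signal $s_n(\theta,u)$ is a continuous function of $(\theta,u)$.
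\item If $\theta_j=\theta'_j$ for $j\geq n$, then in case {\upshape(a)} $u=u'$ for $t<t_*$ near $(x_*,t_*)$, and in case {\upshape(b)} $d_\theta=d_{\theta'}$ near $x_*$.
\item If $\theta_j=\theta'_j$ for $j\geq n$ and $u=u'$ near $(x_*,t_*)$, then $s_n(\theta,u)=s_n(\theta',u')$.
\end{enumerate}
\end{lem}

\begin{proof}
We move $(x_*,t_*)$ to the origin, so that the initial time is $-t_*$. On the line $X+Y=0$ prescribe
\begin{equation}\label{line}
a=a_0(X),\quad A=A_0^\theta(Y),\quad b=B=1,\quad v=\int_0^Xa_0+\int_0^YA_0^\theta,
\end{equation}
with $a_0$ and $A_0^\theta$ extended by zero. Consider the smooth semilinear system obtained from \eqref{L} by omitting $H$ and the subscripts $+$. For small $r$ it has a smooth solution $Z^\theta$ on the triangle
\[
\mathcal G_r=\{X+Y\leq0,\ X\geq-r,\ Y\geq-r\},
\]
with $b,B\geq\frac12$ and $v_X=ab$. This solution depends continuously on $\theta$ in $C^\infty$.

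Both $a$ and $A$ increase towards the past. So they are nonnegative, $a>0$ for $X>0$, and $A>0$ for $Y>0$. Let $X+Y<0$. If $X<0$, the vertical segment from $(X,Y)$ up to the line contains points with $Y'>0$, and hence $a(X,Y)>0$. Symmetrically $A>0$ if $Y<0$. These two facts settle the cases $X=0$ and $Y=0$ as well. Thus $a,A>0$ below the line, and $Z^\theta$ solves \eqref{L} there.

Since $d\sqrt c/dv=2\kappa\sqrt c$, the forms
\[
dt=c^{-1/2}(a^2dX+A^2dY),\qquad dx=c^{1/2}(a^2dX-A^2dY)
\]
are closed. Let $t=x=0$ at the origin. Then $t>0$ on the rest of the line, and $t<0$ at $(-r,0)$ and $(0,-r)$. For $t_0\leq0$ close to zero, $\{t=t_0\}$ is therefore a decreasing curve joining the two legs of $\mathcal G_r$. It is smooth except possibly at the origin, and along it
\begin{equation}\label{curve}
dx=2\sqrt c\,a^2dX=-2\sqrt c\,A^2dY.
\end{equation}
Its endpoints depend continuously on $t_0$ and $\theta$. For $t_0=0$ they have $x<0$ and $x>0$. As the set of controls is compact, these curves cover a rectangle $|x|\leq\rho$, $-\rho'\leq t\leq0$ that is independent of $\theta$.

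On the curve $\{t=-t_*\}$, regard $\Lambda^{-1}(v)$ and $\frac12(b/a+B/A)$ as functions of $x$. By \eqref{curve}, these Cauchy data have $R=b/a>0$ and $S=B/A>0$, and
\[
(R^2+S^2)\,dx=2\sqrt c\,(b^2dX-B^2dY).
\]
Multiply them by $\vartheta(x/\rho)$, where $\vartheta\in\Cc((-1,1))$ equals $1$ on $[-\frac12,\frac12]$.

In case (a) take $0<t_*<\min\{\rho',T\}$ so small that the axes meet the curve in $|x|<\rho/4$. This defines smooth data $d_\theta$. In case (b) take $t_*=0$. The data are then smooth for $x\neq0$, and their energy near $x=0$ is small uniformly in $\theta$. So they depend continuously on $\theta$ in $\mD$. Since $u_0(0)=0$, their norm tends to zero with $\rho$. To obtain $d_\theta$, add a fixed smooth, compactly supported element of $\mathcal U$, choosing $x_*$ outside its support and $\rho$ small. In both cases $R$ and $S$ are initially bounded from below.

Let $u$ be a dissipative solution with data $d_\theta$. Label the characteristics issuing from $|x|\leq\rho/2$ by the coordinates of the corresponding points of the curve. Lemmas~\ref{lem:rep} and~\ref{lem:lower} give a solution $Z$ of \eqref{L}, which equals $Z^\theta$ on the curve by \eqref{curve}. On $\{X+Y\leq-h\}$ with $h>0$, the components $a$ and $A$ of $Z^\theta$ have a positive lower bound. If $Z=Z^\theta$ for $X+Y\leq s<-h$, those of $Z$ therefore stay positive a little longer, and Gr\"onwall's inequality extends the equality. So $Z=Z^\theta$ up to the line $X+Y=0$, and by \eqref{tXY} the two definitions of $t$ and $x$ agree. In particular, $u=\Lambda^{-1}(v)$ for $t\leq0$ near the origin.

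For $X<0$ and $Y\geq-X$ we have $a\leq0$, so $A$ and $B$ are constant in $X$. For $Y<0$ and $X\geq-Y$, similarly, $a$, $b$, and $v$ are constant in $Y$. Thus \eqref{line} turns into \eqref{data}. Characteristics with labels in $Q_{n_1}$ are close to each other at $t=0$, so for large $n_1$ they meet before the final time. Hence $Z$ is a $\theta$-solution on $Q_{n_1}$.

Suppose that $(\theta^k,u^k)\to(\theta,u)$. The characteristics of $u$ are unique, so those of $u^k$ converge to them, and $t^k(X,Y)\to t(X,Y)$. By \eqref{tXY}, any limit provided by Lemma~\ref{lem:comp} has the same $A_+$ as $Z$. For this limit $A_X<0$ on $I_n\times J_n$, so $A\neq0$ a.e.\ there. The signals therefore converge, which proves (i).

If $\theta_j=\theta'_j$ for $j\geq n$, then $Z^\theta=Z^{\theta'}$ on a smaller triangle $\mathcal G_{r'}$. Its level curves again cover all points near the origin with $t\leq0$, and (ii) follows. Moreover, characteristics with small labels cross $t=0$ at the same points for both solutions. If $u=u'$ near the origin, they continue to agree for a short time. By \eqref{vars} and \eqref{L}, the two Lagrangian solutions then agree near $X=Y=0$, and (iii) follows from Lemma~\ref{lem:causal}.
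\end{proof}

Next we program the recursion \eqref{rec}, using two kinds of steps.
\begin{itemize}
\item A \emph{long step} sets $\theta_{n+1}=4$ and $\theta_n=p+\eta$, where $\eta\in\{0,\pm\frac12\}$. Up to errors $O(1/n)$, it gives $s_{n+1}=1$ and $s_n=F_\eta(s_{n+2})$, with $F_\eta(s)=\cl(\eta-qs)$.
\item A \emph{short step} sets $\theta_n=q$. It is used only directly after a long step, so that $s_{n+2}=1+O(1/n)$. Up to an error $O(1/n)$, it gives $s_n=G(s_{n+1})$, with $G(s)=-ps$.
\end{itemize}
Fix $l$ with $q^{2l}p^2\geq2$, and let $L=4l+6$. For $\eta=\pm\frac12$, the compositions
\[
\Phi_{\eta,-1}=F_0^{2l+2}\circ F_\eta,\qquad \Phi_{\eta,1}=F_0^{2l}\circ G\circ F_0\circ G\circ F_\eta
\]
both occupy $L$ levels. The first consists of an odd number of steps and the second of an even number. Both take the value $1$ or $-1$ whenever $|F_\eta(s)|\geq\frac12$. Hence, for $\beta=\pm1$,
\begin{equation}\label{gates}
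|\Phi_{\eta,\beta}(s)|=1\ \text{ if }\eta s\leq0,\qquad \Phi_{\eta,\beta}(s)=\beta\sgn s\ \text{ if }|s|\geq1/q.
\end{equation}

Let $\Omega$ be the space of sequences $\omega=(\omega_m)_{m\geq n_0}$ with $\omega_m=(\eta_m,\beta_m)\in\{\pm\frac12\}\times\{\pm1\}$, equipped with the uniform product measure. Define $\theta(\omega)$ by implementing $\Phi_{\omega_m}$ on the levels $mL\leq n<(m+1)L$, and setting the remaining $\theta_n$ to zero. For a $\theta(\omega)$-solution put $r_m=s_{mL}$. All steps are Lipschitz, so Theorem~\ref{thm:rec} gives
\[
r_m=\Phi_{\omega_m}(r_{m+1})+O(1/m).
\]
By \eqref{gates} there is an $m_1\geq n_1$, independent of $\omega$ and of the solution, such that for $m\geq m_1$
\begin{align}
\eta_mr_{m+1}\leq0\quad&\Longrightarrow\quad|r_m|\geq1/q,\label{digit}\\
|r_{m+1}|\geq1/q\quad&\Longrightarrow\quad|r_m|\geq1/q\ \text{ and }\ \sgn r_m=\beta_m\sgn r_{m+1}.\label{pass}
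\end{align}

\begin{prop}\label{prop:null}
In either case of Lemma~\ref{lem:data}, let $\Omega_0\subset\Omega$ be a Borel set. Let $\omega\mapsto u_\omega$ be a Borel map on $\Omega_0$ such that $u_\omega$ is a dissipative solution on $\R\times[0,T]$ with data $d_{\theta(\omega)}$. Suppose that $u_\omega=u_{\omega'}$ near $(x_*,t_*)$ whenever $\omega$ and $\omega'$ differ in only finitely many places. Then $\Omega_0$ has measure zero.
\end{prop}

\begin{proof}
By Lemma~\ref{lem:data}(i) and (iii), $r_m$ is a Borel function on $\Omega_0$ that depends only on $(\omega_j)_{j\geq m}$. Extend it to $\Omega$ with the same property, setting it to zero on tails that do not occur in $\Omega_0$.

Conditionally on $(\omega_j)_{j>m}$, the event $\eta_mr_{m+1}\leq0$ has probability at least $\frac12$. So it fails for $k$ given consecutive indices with probability at most $2^{-k}$, and almost surely it occurs for infinitely many $m$. By \eqref{digit} and \eqref{pass}, almost every $\omega\in\Omega_0$ then satisfies $r_m\neq0$ and
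\begin{equation}\label{parity}
\sgn r_{m_1}=\beta_{m_1}\cdots\beta_m\sgn r_{m+1}\qquad\text{for all }m\geq m_1.
\end{equation}

Let $f=\sgn r_{m_1}$ on $\Omega_0$ and $f=0$ elsewhere. Let $\iota_m$ be the measure-preserving map that reverses the sign of $\beta_m$. It does not change $r_{m+1}$, so \eqref{parity} gives $f\cdot(f\circ\iota_m)\leq0$ a.e. On the other hand, $f\circ\iota_m\to f$ in $L^2(\Omega)$, since functions of finitely many coordinates are dense. Hence $\int f^2=0$, and this integral is the measure of $\Omega_0$.
\end{proof}

We can now prove our main result.

\begin{thm}\label{thm:main}
Let $T>0$.
\begin{enumerate}[\upshape(a)]
\item No selection of dissipative solutions of \eqref{VW} on $\Cc(\R)\times\Cc(\R)$ is both Borel and local.
\item No selection on a nonempty open subset of $\mD$ is both Borel and initially local.
\end{enumerate}
\end{thm}

\begin{proof}
Given such a selection, let $u_\omega$ be the solution assigned to $d_{\theta(\omega)}$. By Lemma~\ref{lem:data}(ii), Proposition~\ref{prop:null} applies with $\Omega_0=\Omega$. This is a contradiction.
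\end{proof}

Continuity fails even if locality is given up.

\begin{thm}\label{thm:cont}
For every $T>0$ and every selection on $\Cc(\R)\times\Cc(\R)$, there are data $d_k\to d$ in $\Cc(\R)\times\Cc(\R)$ such that $u_{d_k}$ does not converge to $u_d$ in distributions.
\end{thm}

\begin{proof}
Use case (a) of Lemma~\ref{lem:data}, and fix $\omega$ with $\beta_m=1$ for all $m$. Let $\theta^{k,\pm}$ agree with $\theta(\omega)$ for $n<kL$ and equal $\pm4$ for $n\geq kL$. By \eqref{rec}, any solution with this control has $r_k=\pm1+O(1/k)$. By \eqref{pass}, it has $\pm r_{m_1}\geq1/q$ when $k$ is large. Both sequences of controls converge to $\theta(\omega)$. If both sequences of selected solutions converged to the one selected for $\theta(\omega)$, this would contradict Lemma~\ref{lem:data}(i).
\end{proof}

\begin{cor}\label{cor:metric}
Let $\mathsf d$ be a metric on $\mD$. Assume that convergence in $\Cc$ implies convergence in $\mathsf d$, and that convergence in $\mathsf d$ of a sequence bounded in $\mD$ implies convergence in distributions. Then no selection satisfies
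\[
\mathsf d\big((u_d,\partial_tu_d)(t),(u_{d'},\partial_tu_{d'})(t)\big)\leq C\,\mathsf d(d,d'),\qquad 0\leq t\leq T,
\]
for all smooth, compactly supported $d$ and $d'$, even if $C$ may depend on a bound for their norms in $\mD$.
\end{cor}

\begin{proof}
If $d_k\to d$ in $\Cc$, the estimate gives $u_{d_k}(t)\to u_d(t)$ in distributions for every $t$. The solutions are uniformly bounded, so this contradicts Theorem~\ref{thm:cont}.
\end{proof}

Finally, we turn to the viscous equation
\begin{equation}\label{visc}
u_{tt}-c(u)\big(c(u)u_x\big)_x=\nu u_{txx},\qquad \nu>0.
\end{equation}
It is a heat equation for $u_t$, whose source $(c^2u_x)_x-cc'u_x^2\in H^{-1}$ is a locally Lipschitz function of $u\in H^1$. By the contraction principle and the energy identity, each $d\in\mD$ has a unique global solution $u_d^\nu$ with $(u,u_t)\in C([0,\infty);\mD)$ and $u_t\in L^2_{\mathrm{loc}}([0,\infty);H^1)$. Its energy is nonincreasing.

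\begin{thm}\label{thm:visc}
Let $\nu_k\to0$ be any sequence of positive numbers. There is a dense set of $d\in\mD$ such that, for every $T>0$, the sequence $u_d^{\nu_k}$ does not converge in distributions on $\R\times(0,T)$ to a dissipative solution with data $d$.
\end{thm}

\begin{proof}
We show that a limit would be initially local. Let $\nu\leq1$, and let $\zeta$ be the difference of two solutions of \eqref{visc}. Below, constants depend only on $c$ and on a bound for the data in $\mD$, and unlabelled norms are those of $L^2(\R)$. For a weight $0<\phi\leq1$ with $|\phi'|\leq\phi/\nu$, put
\[
N^2=\|\phi\zeta_t\|^2+\|\phi\zeta_x\|^2+\nu^{-2}\|\phi\zeta\|^2,\qquad D=\|\phi\zeta_{tx}\|.
\]
Sobolev's inequality and the energy bound give
\begin{gather*}
\|\phi\zeta\|_\infty+\|\phi\,\Delta(c^2u_x)\|+\|\phi\,\Delta(cc'u_x^2)\|_{L^1}\leq CN,\\
\|\phi\zeta_t\|_\infty+\|\phi^{-1}(\phi^2\zeta_t)_x\|\leq C(D+N/\nu).
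\end{gather*}
Test the equation for $\zeta$ with $\phi^2\zeta_t$, and differentiate the other two terms of $N^2$ directly. This yields
\[
\tfrac12(N^2)'+\nu D^2\leq CND+CN^2/\nu,\qquad\text{hence}\qquad N(t)\leq e^{Ct/\nu}N(0).
\]
With $\phi=1$ we see that $u_d^\nu$ depends continuously on $d$. If the two data agree for $|x-x_*|\leq\rho$, the choice $\phi=e^{-|x-x_*|/\nu}$ gives
\begin{equation}\label{speed}
|\zeta(x,t)|\leq C\nu^{-1}\exp\big((Ct+|x-x_*|-\rho)/\nu\big).
\end{equation}

Now let $\mathcal U\subset\mD$ be nonempty and open, and take the data from case (b) of Lemma~\ref{lem:data}. Let $\Omega_T$ be the set of $\omega$ for which the viscous solutions with data $d_{\theta(\omega)}$ converge on $\R\times(0,T)$ to a dissipative solution $u_\omega$ with these data. By the energy bound, the convergence is locally uniform on $\R\times[0,T]$.

A sequence of continuous maps converges on a Borel set, and its limit is Borel. Definition~\ref{def:diss} amounts to countably many Borel conditions on $u$ and its distributional derivatives. So $\Omega_T$ and $\omega\mapsto u_\omega$ are Borel. By \eqref{speed} and Lemma~\ref{lem:data}(ii), Proposition~\ref{prop:null} applies, and $\Omega_T$ has measure zero. Any $\omega$ outside $\bigcup_{k\geq1}\Omega_{1/k}$ gives data in $\mathcal U$ with the required property.
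\end{proof}

\begin{rem}
We have not examined whether every limit point of $u_d^{\nu_k}$ is dissipative. Theorem~\ref{thm:visc} says that the sequence either has several limit points or converges to a function that is not a dissipative solution.
\end{rem}

\appendix
\section{Focusing with smooth data}

The packet $J_n$ has to break within a time $o(w_n)$, although the backward waves in the ramps break inside it and make the solution rough. The following lemma shows that a polynomial correction of the data suffices.

\begin{lem}\label{lem:focus}
There is an absolute integer $m_*$ with the following property. If $Z$ is a solution on $Q_n$ with admissible data and $\Pi_nA(\xi_n,\cdot)=0$, then $|A(\xi_n,Y)|\leq Cn^{-7}\eps_n^4$ for almost every $Y\in J_n$.
\end{lem}

\begin{proof}
Write $\eps=\eps_n$, $\delta=\eps^{1/3}$, and $\varrho=n^{-7}\eps^3$. Let $E=\|A(\xi_n,\cdot)\|_{L^\infty(J_n)}$, so that $E\leq C\eps^{4/3}$. We may assume that $E>0$. For a function $g$ on $J_n$, let $[g]_m$ be its distance in $L^\infty(J_n)$ from the polynomials of degree at most $m$.

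We first remove the region where $A$ may vanish. Choose $X_E\in(X_{n+1},\xi_n)$ with $\int_{X_E}^{\xi_n}a_0^2=2E$. By Lemma~\ref{lem:apriori}(ii),
\[
A(X_E,Y)=A(\xi_n,Y)+2E+O(E/n)\quad\text{on }J_n.
\]
So $0<A(X_E,\cdot)\leq4E$, and $A>0$ on $[0,X_E]\times J_n$. Put
\[
\Psi(X,Y)=\int_X^{X_E}\kappa Ba_+^2\,dX'=A(X,Y)-A(X_E,Y).
\]
On $J_n$, the function $A_0$ is a polynomial of degree at most $m_*$. The hypothesis therefore gives
\begin{equation}\label{E}
E\leq C[A(\xi_n,\cdot)]_{m_*}\leq C[\Psi(0,\cdot)]_{m_*}+CE/n.
\end{equation}

Next consider a ramp $\mT$ of level $n$, with left endpoint $\hat X$. By \eqref{ramp}, $b=1+O(\eps^2)$ on $\mT$, and across $\mT$ the functions $A$ and $v$ vary by $O(\eps^4)$ and $O(\eps^2)$. Hence, for $X\in\mT$,
\[
a(X,Y)=a_0(X)-g_\mT(Y)+O(\eps^4),\qquad g_\mT(Y)=\int_0^Y(\kappa A_+^2)(\hat X,Y')\,dY'.
\]
If $\mT\subset V_j$, then $g_\mT=\tau_j+O(n^{-8}\eps^2)$, as in the proof of Lemma~\ref{lem:apriori}. So for $Y\in J_n$ the value $g_\mT(Y)$ lies in the range of the affine function $a_0|_\mT$. Computing the measure of $\{a>0\}$ by means of \eqref{ramp}, we get
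\begin{equation}\label{rampint}
\int_\mT\kappa Ab^2H(a)\,dX=(\kappa A)(\hat X,Y)\,\frac{\max_\mT a_0-g_\mT(Y)}{|a_0'|}+O(n^2\eps^3|\mT|).
\end{equation}
Summed over all ramps, the errors are $O(\varrho)$.

Let $\mathcal X$ be $[0,X_E]$ with the interiors of the ramps removed. By Lemma~\ref{lem:apriori}(iii), up to a null set it splits into a set $\mathcal L$ on which $a>0$ throughout $J_n$, and a set on which $a<0$ throughout $J_n$. For $g=a,b$, let $[g]_m$ be the essential supremum of $[g(X,\cdot)]_m$ over $\mathcal L$. For the other functions take the supremum over $\mathcal X$. Define
\[
\mathsf e_m=\eps^{-1/2}[a]_m+[b]_m+[B]_m+[v]_m+\varrho,\qquad \mathsf f_m=\eps^{-1}[A]_m.
\]
The seminorms decrease with $m$, can be moved inside integrals in $X$, and satisfy
\[
[gh]_{m+k}\leq2\big(\|g\|_\infty[h]_k+\|h\|_\infty[g]_m\big),\qquad \Big[\int_0^Yg\,dY'\Big]_{m+1}\leq[g]_m.
\]
As $|v|\leq C\delta$, Taylor's formula also gives $[\kappa(v)]_{11m}\leq C([v]_m+\delta^{12})\leq C\mathsf e_m$.

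Put $m'=25m+1$, and apply these rules to the integrated form of \eqref{L}, using $a\leq C\delta$ and $0<A\leq C\eps$. In the equation for $B$, only $\mathcal L$ and the ramps contribute, and for the latter we use \eqref{rampint}. We obtain
\[
[a]_{m'}\leq C\eps^2(\mathsf e_m+\mathsf f_m),\quad [b]_{m'}\leq C\delta\,\mathsf e_m,\quad [v]_{m'}+[B]_{m'}\leq C\eps(\mathsf e_m+\mathsf f_m)+C\varrho.
\]
In $\Psi$ the ramps contribute $O(n^{-9}\eps^4)$. Since $\int a_0^2\leq C\eps$ and $\int a_0\leq C\sqrt\eps$ on $[0,X_E]$, it follows that
\begin{equation}\label{Psi}
[\Psi]_{m'}\leq C\eps\,\mathsf e_m,\qquad\text{hence}\qquad \mathsf f_{m'}\leq C(\mathsf e_m+E/\eps).
\end{equation}
Together these estimates give
\[
\mathsf e_{m''}\leq C\delta(\mathsf e_m+E/\eps)+C\varrho.
\]

Start from $\mathsf e_0\leq C$ and iterate ten times. Since $\delta^{10}\leq\varrho$, we reach an absolute integer $m$ with $\mathsf e_m\leq C(\varrho+\delta E/\eps)$. Define $m_*=m'$. Then \eqref{E} and \eqref{Psi} yield $E\leq C\eps\varrho+C(\delta+1/n)E$. For large $n_0$ this gives $E\leq C\eps\varrho$, as claimed.
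\end{proof}

\end{document}
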